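\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\F}{\mathbb F}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title{Lower central factors of Burnside groups\\ and Engel Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sintro}

In \cite{ar1} and \cite{ar2}, Adian and Repin take up the following question. Let $R(d,p)$ be the largest finite $d$-generator group of prime exponent $p$, which exists by Kostrikin's theorem \cite{ko}. How large is its nilpotency class? The same may be asked of the free $d$-generator Lie algebra with the Engel identity $(\ad x)^n=0$.

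Adian and Repin prove exponential lower bounds. In particular, the class of $R(2,p)$ is at least $2^{p/15}$ for large $p$; see also the survey \cite{vz}. To our knowledge this bound has not been improved.

Here we determine how far the lower central factors of these groups and Lie algebras stay as large as those of a free group. For three or more generators there is a sharp threshold, at weight $e^{p/e+o(p)}$. Below it the exponent law removes a vanishing proportion of the basic commutators, and above it the law removes almost all of them. For two generators, the proportion removed is vanishing up to weight $2^{p/2-o(p)}$. The same holds for $n$-Engel Lie algebras over any field, with $n$ in place of $p$. Consequently, for an absolute constant $c>0$,
\[
\operatorname{class}R(2,p)\ \ge\ c\,2^{p/2}/p,
\qquad
\operatorname{class}R(3,p)\ \ge\ c\,e^{p/e}\ \ge\ c\,2^{0.53\,p}.
\]
We do not determine the class itself. The upper bounds in \cite{vz} are towers of exponentials, and our method does not say where the lower central series ends.

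The results are stated as Theorem~\ref{tmain} and Corollary~\ref{cmain} in \S\ref{stheorem}. In \S\ref{sreduction} we bound the ranks of the lower central factors from below by counting monomials, and from above by counting words without long chains. The two counts are made in \S\ref{sproof}. In \S\ref{sinterpretation} we explain why they give the same threshold.

Comparing a number of relations with the dimension of a free object is a classical device, used by Higman \cite{hi} for nil algebras and by Golod and Shafarevich \cite{gs}. What makes it effective here is that the Engel relations already span an ideal, and the $p$-th powers already form a normal subset. Their consequences need not be counted separately. The rewriting of words in Lemma~\ref{lchain} is a Lie version of an argument of Shirshov \cite{sh} and Latyshev \cite{lat} for associative identities. The probabilistic input is the theorem of Devroye \cite{de} and Pittel \cite{pi} on the height of a random recursive tree.

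\section{The Theorem}\label{stheorem}

Throughout, $d\ge2$ and $n\ge2$ are integers, $p$ is a prime, $K$ is an arbitrary field, and $\log$ is the natural logarithm. Let $L$ be the free Lie algebra over $K$ on $x_1,\ldots,x_d$. Its component $L_m$ of degree $m$ has dimension
\[
l_m=\frac1m\sum_{i\mid m}\mu(m/i)\,d^{\,i}.
\]
This is also the number of basic commutators of weight $m$ in a free group of rank $d$. We have
\begin{equation}\label{ewitt}
l_m\ \ge\ \frac{d^m}{2m}.
\end{equation}
For $m\le3$ this is immediate, and for $m\ge4$ it follows from $ml_m\ge d^m-2d^{m/2}$.

Let $E(d,n)$ be the quotient of $L$ by the ideal generated by all elements $(\ad x)^ny$. Let $B(d,p)$ be the free $d$-generator group of exponent $p$; it has the same lower central factors as $R(d,p)$. For $X=E(d,n)$ or $X=B(d,p)$, put
\[
r_m(X)=\dim\gamma_m(X)/\gamma_{m+1}(X),
\]
the dimension being over $K$ or $\F_p$ respectively. Then $r_m(X)\le l_m$. Finally, put
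\[
\delta_d(m,n)=
\begin{cases}
n^2m^2\,2^{-n}&\text{if } d=2,\\
m^e\,e^{-n}&\text{if } d\ge3.
\end{cases}
\]

\begin{theorem}\label{tmain}
\begin{enumerate}
\item There is an absolute constant $C$ such that, for all $m\ge1$,
\begin{align*}
r_m(B(d,p))&\ge\bigl(1-C\,\delta_d(m,p)\bigr)\,l_m,\\
r_m(E(d,n))&\ge\bigl(1-Cn\,\delta_d(m,n)\bigr)\,l_m.
\end{align*}
\item Given $d$ and $\epsilon>0$, there are $\eta>0$ and $n_0$ such that
\[
r_m(E(d,n))\le\exp(-m^\eta)\,l_m
\qquad\text{whenever } n\ge n_0 \text{ and } m\ge e^{(1/e+\epsilon)n}.
\]
The same holds for $B(d,p)$, with $p$ in place of $n$.
\end{enumerate}
\end{theorem}

Thus, for fixed $d\ge3$ and $p\to\infty$, the ratio $r_m(B(d,p))/l_m$ tends to $1$ if $m\le e^{(1/e-\epsilon)p}$, and to $0$ if $m\ge e^{(1/e+\epsilon)p}$.

\begin{corollary}\label{cmain}
There is an absolute constant $c>0$ such that
\[
\operatorname{class}R(2,p)\ge c\,\frac{2^{p/2}}{p},
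\qquad
\operatorname{class}E(2,n)\ge c\,\frac{2^{n/2}}{n^{3/2}},
\]
and, for $d\ge3$,
\[
\operatorname{class}R(d,p)\ge c\,e^{p/e},
\qquad
\operatorname{class}E(d,n)\ge c\,\frac{e^{n/e}}{n^{1/e}}.
\]
Moreover, $\log_2\log_p|R(2,p)|\ge c\,2^{p/2}/p$ for all large $p$.
\end{corollary}

\begin{proof}
The class is always at least $1$. By part (1) of the theorem it is at least $m$ whenever $C\delta_d(m,p)\le\frac12$, respectively $Cn\delta_d(m,n)\le\frac12$. Solving for $m$ gives the four bounds. For such $m$ we also have $\log_p|R(2,p)|\ge l_m/2\ge2^m/(4m)$, which gives the last assertion.
\end{proof}

\section{Reduction of the proof to counting}\label{sreduction}

Let $N_j$ be the number of necklaces of length $j$ in $d$ letters. Then $N_1=d$ and
\begin{equation}\label{enecklace}
N_j=\sum_{i\mid j}l_i=\frac1j\sum_{i\mid j}\varphi(j/i)\,d^{\,i}
\ \le\ \frac{d^j}{j}+d^{j/2}\ \le\ \frac{3d^j}{j}.
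\end{equation}
Take commuting variables, $N_j$ of them having weight $j$ for each $j\ge1$. A monomial $M$ in these variables has a {\em degree}, which is its number of factors, and a {\em weight} $\wt M$, which is the sum of the weights of the factors. We use two counts.
\begin{itemize}
\item $b(m,n)$ is the number of monomials of weight $m$ and degree at least $n$.
\item $\beta(m,n)$ is the number of non-empty finite sequences of monomials, each of degree at least $n$, whose weights add up to at most $m$.
\end{itemize}
Both counts can only decrease if there are fewer variables of each weight.

\begin{proposition}\label{plie}
$r_m(E(d,n))\ge l_m-(n+1)\,b(m,n+1)$.
\end{proposition}

\begin{proof}
Choose a homogeneous basis of $L$. For each basis element $v$ take a variable $t_v$ of weight $\deg v$. For a monomial $M=t_{v_1}\cdots t_{v_n}$ and a basis element $y$, put
\[
f(M,y)=\sum(\ad u_1)\cdots(\ad u_n)\,y,
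\]
the sum being over the distinct rearrangements $(u_1,\ldots,u_n)$ of $(v_1,\ldots,v_n)$. Let $J$ be the span of these elements. It is a graded subspace of $L$.

If $x=\sum t_vv$, with $v$ running over a finite part of the basis, then the coefficients of $(\ad x)^ny$ are the corresponding $f(M,y)$. Specializing, we obtain
\begin{equation}\label{eengel}
(\ad x)^ny\in J\otimes S\qquad\text{for all } x,y\in L\otimes S,
\end{equation}
where $S$ is any commutative $K$-algebra.

We claim that $J$ is an ideal. Let $z\in L$, and let $S$ be obtained from $K$ by adjoining the $t_v$ and an element $\tau$ with $\tau^2=0$. Then $1+\tau\ad z$ is an automorphism of $L\otimes S$, so it takes $(\ad x)^ny$ to another element of the form (\ref{eengel}). Take $x=\sum t_vv$ and extract the coefficient of $\tau M$. This gives $[z,f(M,y)]\in J$, as claimed.

By (\ref{eengel}), $L/J$ is a quotient of $E(d,n)$, and so $r_m(E(d,n))\ge l_m-\dim J_m$. If $f(M,y)$ has degree $m$, then $Mt_y$ is a monomial of weight $m$ and degree $n+1$. Each such monomial comes from at most $n+1$ pairs $(M,y)$. Since $l_j\le N_j$, the proposition follows.
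\end{proof}

\begin{proposition}\label{pgroup}
$r_m(B(d,p))\ge l_m-\beta(m,p)$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the free associative algebra $\F_p\langle X_1,\ldots,X_d\rangle$ modulo the words of length greater than $m$. Let $\m$ be its ideal generated by the $X_i$. Let $P$ be the group generated by the elements $1+X_i$, and put $P_j=P\cap(1+\m^j)$. Then $P$ is a finite $p$-group of class at most $m$.

The graded object associated to the mod $p$ dimension subgroups of a free group is the free restricted Lie algebra (Lazard \cite{laz}). Hence, for $j\le m$, the group $P_j/P_{j+1}$ is elementary abelian of rank
\[
l'_j=\sum_{i\ge0,\ p^i\mid j}l_{j/p^i},
\qquad\text{and}\qquad l_j\le l'_j\le N_j.
\]
Lift bases of these factors, in order of increasing $j$, to elements $1+z_1,\ldots,1+z_s$ of $P$. Every $g\in P$ can then be written as
\[
g=(1+z_1)^{a_1}\cdots(1+z_s)^{a_s},\qquad 0\le a_i<p.
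\]

Take central variables $t_1,\ldots,t_s$, where $t_i$ has weight $j$ if $1+z_i$ was lifted from $P_j/P_{j+1}$. For $k<p$, the binomial coefficient $\binom{t_i}{k}$ is a polynomial of degree $k$ over $\F_p$, and it has no constant term if $k>0$. Put
\[
g(t)=\prod_{i=1}^s\ \sum_{k=0}^{p-1}\binom{t_i}{k}z_i^k\ \in\ \Lambda[t_1,\ldots,t_s].
\]
Every element of $P$ is a value of $g(t)$ at a point of $\F_p^s$. The constant term of $g(t)$ is $1$, and the coefficient of a monomial $M$ lies in $\m^{\wt M}$. Therefore
\[
g(t)^p-1=(g(t)-1)^p=\sum_{\deg M\ge p}M\,y_M,
\qquad y_M\in\m^{\wt M}.
\]

Let $Y$ be the span of all non-empty products of the elements $y_M$. Such a product is zero if the weights add up to more than $m$, so $\dim Y\le\beta(m,p)$. Since $Y$ is a nilpotent subalgebra, $1+Y$ is a group. It contains the $p$-th power of every element of $P$, and hence the normal subgroup $P^p$ that these powers generate. The group $G=P/P^p$ thus satisfies
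\[
\log_p|G|\ \ge\ l_1+\cdots+l_m-\beta(m,p).
\]
Now $G$ is a quotient of $B(d,p)$ of class at most $m$. Its $j$-th lower central factor has rank at most $l_j$ for $j<m$, and at most $r_m(B(d,p))$ for $j=m$. The proposition follows.
\end{proof}

We turn to upper bounds. Let $A=K\langle x_1,\ldots,x_d\rangle\supset L$. Let $I$ be the two-sided ideal of $A$ generated by the elements
\[
\sum_{\sigma\in S_n}v_{\sigma(1)}\cdots v_{\sigma(n)},\qquad v_1,\ldots,v_n\in L.
\]
It is graded. Put $\alpha(m,n)=\dim(A/I)_m$. Clearly
\begin{equation}\label{esubmult}
\alpha(m,n)\le d^m,\qquad
\alpha(m+m',n)\le\alpha(m,n)\,\alpha(m',n).
\end{equation}

\begin{proposition}\label{pupper}
We have $r_m(E(d,n))\le d\,\alpha(m-1,n)$. For $p\ge3$ and $K=\F_p$, we have $r_m(B(d,p))\le d\,\alpha(m-1,p-1)$.
\end{proposition}

\begin{proof}
In both cases consider the graded Lie algebra $\bigoplus_j\gamma_j/\gamma_{j+1}$. It is generated by $d$ elements of degree $1$, and it satisfies the identity
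\[
\sum_{\sigma\in S_n}(\ad v_{\sigma(1)})\cdots(\ad v_{\sigma(n)})=0.
\]
For $E(d,n)$ this is the full linearization of the Engel identity. For $B(d,p)$ it holds with $n=p-1$, by the theorem of Magnus and Sanov; see \cite[Chapter 2]{vl}. So $A/I$ acts through the adjoint representation. The component of degree $m$ is obtained by applying $(A/I)_{m-1}$ to the $d$ generators.
\end{proof}

Let $w=w_1\cdots w_r$ be a word over a totally ordered alphabet. A {\em chain} of length $n$ in $w$ is a sequence of positions $i_1<\cdots<i_n$ such that, for each $s<n$,
\[
w_{i_s}>w_j\qquad\text{for all } j \text{ with } i_s<j\le i_n.
\]
A word with a chain of length $n$ has chains of all smaller lengths.

\begin{lemma}\label{lchain}
Assign an element of $L$ to each letter of a totally ordered alphabet, and thereby an element of $A$ to each word. Modulo $I$, the image of a word $w$ is a linear combination of images of rearrangements of $w$ that have no chain of length $n$.
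\end{lemma}

\begin{proof}
Suppose that $i_1<\cdots<i_n$ is a chain in $w$. Write $w=a\,u_1\cdots u_n\,a'$, where $u_s$ begins at position $i_s$ and $u_n$ is a single letter. The first letter of $u_s$ is strictly larger than its other letters. Hence, in the free associative algebra on the alphabet, the left-normed commutator $[u_s]$ of these letters equals $u_s$ plus a combination of lexicographically smaller rearrangements. The first letters of $u_1,\ldots,u_n$ decrease strictly. It follows that
\[
a\Bigl(\sum_{\sigma\in S_n}[u_{\sigma(1)}]\cdots[u_{\sigma(n)}]\Bigr)a'
\]
equals $w$ plus a combination of smaller rearrangements of $w$. The image of this element lies in $I$. Induction on the lexicographic order finishes the proof.
\end{proof}

\section{The Proof}\label{sproof}

The theorem will follow from two estimates.

\begin{proposition}\label{pmonomials}
There is an absolute constant $C_1$ such that
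\[
b(m,n)\le C_1\,\delta_d(m,n)\,\frac{d^m}{m}.
\]
\end{proposition}

\begin{proposition}\label{pwords}
Given $d$ and a positive number $\kappa<e$, there is $m_0$, independent of $K$, such that $\alpha(m,n)\le d^m/2$ whenever $m\ge m_0$ and $n\le\kappa\log m$.
\end{proposition}

We first deduce Theorem~\ref{tmain} from these.

The inequality for $E(d,n)$ in part (1) follows from Propositions~\ref{plie} and \ref{pmonomials} and (\ref{ewitt}), since $b(m,n+1)\le b(m,n)$.

For $B(d,p)$, put $\theta=C_1\delta_d(m,p)$. We show that $r_m(B(d,p))\ge(1-8\theta)l_m$, and for this we may assume $\theta\le\frac12$. For $i\le m$ we have $\delta_d(i,p)\le(i/m)\,\delta_d(m,p)$, so Proposition~\ref{pmonomials} gives
\[
b(i,p)\le\frac{\theta}{m}\,d^{\,i}.
\]
An integer $i\le m$ has at most $m^{r-1}$ compositions into $r$ parts. Hence the number of sequences of $r$ monomials of degree at least $p$ and total weight $i$ is at most $\theta^rd^{\,i}/m$. Summing over $r\ge1$ and $i\le m$, we get
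\[
\beta(m,p)\le\frac{4\theta\,d^m}{m}\le8\theta\,l_m.
\]
Proposition~\ref{pgroup} now completes the proof of part (1).

For part (2), put $m_1=\lceil e^{(1/e+\epsilon/2)n}\rceil$. Apply Proposition~\ref{pwords} with $\kappa=(1/e+\epsilon/2)^{-1}$. It gives $\alpha(m_1,n)\le d^{m_1}/2$ for large $n$. By (\ref{esubmult}) and (\ref{ewitt}),
\[
d\,\alpha(m-1,n)\ \le\ d^m\,2^{-\lfloor(m-1)/m_1\rfloor}
\ \le\ 2m\,2^{-\lfloor(m-1)/m_1\rfloor}\,l_m.
\]
If $m\ge e^{(1/e+\epsilon)n}$, then $m_1\le2m^{1-2\eta}$ for some $\eta>0$ depending only on $\epsilon$. So the last expression is at most $\exp(-m^\eta)\,l_m$ when $n$ is large. Proposition~\ref{pupper} gives both assertions of part (2), the second on taking $n=p-1$.

\subsection{Proof of Proposition~\ref{pmonomials}}

Fix a real number $u$ with $1\le u\le e$ and $u<d$. Write
\[
H(t)=\prod_{j\ge1}(1-ut^j)^{-N_j}=\sum_{m\ge0}h_mt^m.
\]
Then $h_m$ is the sum of $u^{\deg M}$ over the monomials $M$ of weight $m$. In particular,
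\begin{equation}\label{emarkov}
b(m,n)\le u^{-n}h_m.
\end{equation}

Logarithmic differentiation gives
\[
mh_m=\sum_{r=1}^m\pi_rh_{m-r},
\qquad\text{where}\quad \pi_r=\sum_{j\mid r}jN_j\,u^{r/j}.
\]
By (\ref{enecklace}) and $u<d$,
\[
\pi_r\ \le\ 3u\sum_{j\mid r}d^{\,j+r/j-1}
\ =\ 3u\,d^r\sum_{j\mid r}d^{-(j-1)(r/j-1)}.
\]
In the last sum the term $j=r$ equals $1$, and a term with $j<r$ is at most $2^{1-j}$. So $\pi_r\le9u\,d^r\le25\,d^r$. Therefore
\[
mh_m\ \le\ 25\,d^m\sum_{i<m}h_id^{-i}
\ \le\ 25\,d^m\prod_{j=1}^m(1-ud^{-j})^{-N_j}.
\]

For $j\ge2$, the number $z=ud^{-j}$ satisfies $z\le2^{1-j}\le\frac12$. Using (\ref{enecklace}) again, we find
\[
-N_j\log(1-z)\ \le\ N_j(z+z^2)\ \le\ \frac uj+u\,2^{-j/2}+3u\,2^{1-j}.
\]
The sum of these bounds over $2\le j\le m$ is at most $u\log m$ plus an absolute constant. The factor with $j=1$ is $(1-u/d)^{-d}$. With (\ref{emarkov}) this gives, for an absolute constant $C_2$,
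\[
b(m,n)\ \le\ C_2\,(1-u/d)^{-d}\,u^{-n}\,m^u\,\frac{d^m}{m}.
\]

If $d\ge3$, take $u=e$, and note that $(1-e/d)^{-d}\le(1-e/3)^{-3}$. If $d=2$, take $u=2-2/n$. Then $(1-u/2)^{-2}=n^2$, $u^{-n}\le4\cdot2^{-n}$ and $m^u\le m^2$. In both cases we obtain the asserted bound.\qed

\subsection{Chains in a random permutation}\label{sstrees}

Let $w$ be a permutation of $N$ ordered letters. Adjoin a root, regarded as larger than all the letters. Make each letter a child of the nearest larger letter to its left, or of the root if there is none. This is the standard bijection between permutations and rooted labelled trees whose labels decrease away from the root; see \cite[\S1.5]{st}, where the order is reversed. Such trees are called {\em recursive}.

The ancestors of a letter, other than the root, are the earlier letters that exceed everything after them up to and including that letter. Hence the height of the tree is the greatest length of a chain in $w$.

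The theorem of Devroye \cite{de} and Pittel \cite{pi} states that the height of a uniformly random recursive tree on $N$ vertices, divided by $\log N$, tends to $e$ in probability. We use it in the following form.

\begin{lemma}\label{lheight}
Let $\kappa'<e$. The probability that a uniformly random permutation of $N$ letters has a chain of length at least $\kappa'\log N$ tends to $1$ as $N\to\infty$.
\end{lemma}

\subsection{Proof of Proposition~\ref{pwords}}

A word in $d$ letters has no chain of length greater than $d$. We therefore cut words into blocks, and use the blocks as letters.

Choose $\kappa'<e$ and an integer $k>4$ with $\kappa'(1-4/k)\ge\kappa$. Order the generators, and let $x$ be the largest. A {\em mark} of a word $w=w_1\cdots w_m$ is a position $i\ge2$ such that
\[
w_{i-1}\ne x,\qquad w_i=w_{i+1}=\cdots=w_{i+k-1}=x.
\]
Cutting $w$ just before each mark, we write
\[
w=a\,B_1\cdots B_r\,a'.
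\]
Here $a$ is the part before the first mark, and $a'$ begins at the last mark. If there are no marks, we take $a=w$, $r=0$ and $a'$ empty. The words $B_i$ are the {\em blocks} of $w$.

Each block has the form $x^jz$, where $j\ge k$, the word $z$ begins and ends with letters other than $x$, and $z$ has no factor $x^k$. This has two consequences.

First, rearranging the blocks of $w$ gives a word with the same $a$ and $a'$, whose blocks are the rearranged ones. So the words of length $m$ fall into classes, each consisting of all the rearrangements of the blocks of one word.

Second, a block $B$ is lexicographically larger than each of its non-trivial cyclic shifts, because each of these begins with fewer than $j$ letters $x$. Thus $B$ is a Lyndon word for the reversed order on the generators. By \cite[Theorem 5.1]{re}, there is a homogeneous element $\langle B\rangle$ of $L$ equal to $B$ plus an integral combination of smaller words. The elements
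\[
\langle w\rangle=a\,\langle B_1\rangle\cdots\langle B_r\rangle\,a'
\]
therefore form a basis of $A_m$, since $w$ is the largest word occurring in $\langle w\rangle$.

Put $t=\lceil3\log_2m\rceil$, and call a block {\em long} if its length is at least $t$. Order the set of all possible blocks totally, in such a way that long blocks exceed all others. Call $w$ {\em reducible} if $B_1\cdots B_r$, as a word in this alphabet, has a chain of length $n$. Apply Lemma~\ref{lchain}, with the assignment $B\mapsto\langle B\rangle$, to each class. It shows that $(A/I)_m$ is spanned by the $\langle w\rangle$ with $w$ not reducible. It remains to prove that a uniformly random word $w$ is reducible with probability tending to $1$ as $m\to\infty$, uniformly for $n\le\kappa\log m$.

If two long blocks of $w$ are equal, then $w$ has two equal non-overlapping factors of length $t$. The probability of this is at most $m^2d^{-t}\le1/m$.

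Next we count long blocks. Put $q=\lceil t/k\rceil$. Divide $w$ into as many disjoint windows of length $1+k+qk$ as possible. Call a window {\em good} if it consists of a letter other than $x$, then $x^k$, and then $q$ groups of $k$ letters, each group beginning with a letter other than $x$. The windows are good independently, each with probability at least
\[
2^{-q-1}d^{-k}\ \ge\ \tfrac18\,d^{-k}\,m^{-3/k}.
\]
The second position of a good window is a mark. The next mark, if there is one, lies beyond the first letter of the last group. So every good window, with at most one exception, contains the beginning of a long block. The number of windows is of order $m/\log m$. By Chebyshev's inequality, the number $N$ of long blocks is at least $m^{1-4/k}$ with probability tending to $1$.

Finally, condition on a class in which the long blocks are distinct and $N\ge m^{1-4/k}$. The long blocks then appear in uniformly random order. By Lemma~\ref{lheight}, with probability tending to $1$ uniformly over these classes, the sequence of long blocks has a chain of length at least
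\[
\kappa'\log N\ \ge\ \kappa\log m\ \ge\ n.
\]
The other blocks are smaller than all long blocks, so this is also a chain in $B_1\cdots B_r$. Hence $w$ is reducible.\qed

\section{Interpretation}\label{sinterpretation}

The agreement of the two thresholds is easiest to see in multilinear degrees. Let $K$ have characteristic zero, and let $m\ge2$. Let $c_m(n)$ be the dimension of the multilinear component of $E(m,n)$. For the free Lie algebra the corresponding dimension is $(m-1)!$. Let $T_m$ be a uniformly random recursive tree on $m$ vertices. Let $s(m,j)$ be the number of permutations of $m$ letters with $j$ cycles.

\begin{proposition}\label{pmultilinear}
We have
\[
1-(n+1)\frac{s(m,n+1)}{(m-1)!}
\ \le\ \frac{c_m(n)}{(m-1)!}
\ \le\ \operatorname{Prob}\,(T_m\text{ has height less than }n).
\]
In particular, $c_m(n)>0$ whenever $(n+1)\,m^e<e^n$.
\end{proposition}

\begin{proof}
In the proof of Proposition~\ref{plie}, take $d=m$ and a multihomogeneous basis of $L$. On a given set of $j$ generators there are $(j-1)!$ multilinear basis elements, as many as there are cycles on that set. So there are $(n+1)s(m,n+1)$ pairs $(M,y)$ that use each generator exactly once. This gives the first inequality.

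The multilinear component is spanned by the elements
\[
(\ad x_{w_1})\cdots(\ad x_{w_{m-1}})\,x_m,
\]
where $w$ is a permutation of $1,\ldots,m-1$. By Lemma~\ref{lchain}, the permutations without a chain of length $n$ suffice. The bijection of \S\ref{sstrees} gives the second inequality.

For $u\ge1$ we have $1+u/i\le(1+1/i)^u$, and so
\[
s(m,n+1)\,u^{n+1}\ \le\ u(u+1)\cdots(u+m-1)\ \le\ u\,(m-1)!\,m^u.
\]
Taking $u=e$ gives the last assertion.
\end{proof}

It is well known that $s(m,n+1)/(m-1)!$ is the expected number of vertices of $T_m$ at depth $n$. Up to the factor $n+1$, then, counting the Engel relations is the first moment estimate for the height of $T_m$. The theorem of Devroye and Pittel says that this estimate gives the correct constant $e$. This is why the two halves of Theorem~\ref{tmain} meet.

With two generators the choice $u=e$ is not available, because $H(1/d)$ has the factor $(1-u/d)^{-d}$. Monomials in which a generator is repeated many times then become significant. In this case we have shown only that the transition lies between $e^{0.346n}$ and $e^{0.368n}$ for large $n$.

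\end{document}
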